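\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\wh=\widehat
\let\wt=\widetilde
\let\lam=\lambda
\let\e=\varepsilon
\def\R{\mathbb R}\def\C{\mathbb C}\def\N{\mathbb N}\def\Z{\mathbb Z}
\def\Q{\mathbb Q}\def\HH{\mathbb H}\def\DD{\mathbb D}
\def\cS{\mathcal S}\def\cF{\mathcal F}\def\cL{\mathcal L}\def\cW{\mathcal W}
\def\cU{\mathcal U}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cD{\mathcal D}
\def\fg{\mathfrak g}\def\fk{\mathfrak k}\def\fl{\mathfrak l}
\def\fn{\mathfrak n}\def\fv{\mathfrak v}\def\fa{\mathfrak a}
\def\eqdefa{\overset{\rm def}{=}}
\def\andf{\quad\hbox{and}\quad}
\def\with{\quad\hbox{with}\quad}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
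\numberwithin{equation}{section}

\begin{document}
\title[The range of the Schwartz class]{The Fourier transform of Schwartz functions on nilpotent groups and on commutative spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bahouri, Chemin and Danchin described the Fourier transforms of Schwartz functions on the Heisenberg group $\HH^d$ by means of singular difference operators and a matching condition. We describe them on every simply connected nilpotent Lie group, by one condition of polynomial approximation. On $\HH^d$ we also show that they are, up to an explicit factor, restrictions of rapidly decreasing functions of Euclidean variables. A description by Euclidean Schwartz functions is then proved for every $K$-type on every Gelfand pair $(G,K)$ of polynomial growth. For the trivial type this is the Schwartz correspondence, conjectured by Fischer, Ricci and Yakimova for nilpotent pairs and posed in general by Astengo, Di Blasio and Ricci.
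\end{abstract}
\maketitle

\section{Introduction}

This paper is about the range of the Schwartz class by the Fourier transform. On $\R^n$ that range is the Schwartz class itself, which is why tempered distributions have a Fourier transform. There are two classical ways to recognize a smooth function of the frequency. One may differentiate it or, following Jackson and Bernstein, measure how well polynomials approximate it. We shall see that the second way remains available in great generality.

Let $N$ be a connected and simply connected nilpotent Lie group. The Fourier transform of $f\in L^1(N)$ is the field of operators
$$\wh f(\pi)=\pi(f)\eqdefa\int_N f(x)\pi(x)\,dx,\qquad \pi\in\wh N.$$
Its range is hard to describe; see \cite{LR,BBL} for compactly supported functions and for the group $C^*$-algebra. For the Schwartz class of the Heisenberg group $\HH^d$, a first description, by asymptotic series, is due to Geller \cite{Ge}. Bahouri, Chemin and Danchin \cite{BCD} obtained one that is suited to duality. They work with matrix coefficients in the basis of rescaled Hermite functions $H_{n,\lam}$. For $\wh w=(n,m,\lam)$ in $\wt\HH^d\eqdefa\N^{2d}\times(\R\setminus\{0\})$ and $Y=(y,\eta)$ in $\R^{2d}$, set
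\begin{equation}\label{FH}
\begin{aligned}
\cF_\HH f(\wh w)&\eqdefa\int_{\HH^d}\overline{e^{is\lam}\cW(\wh w,Y)}\,f(Y,s)\,dY\,ds,\\
\cW(\wh w,Y)&\eqdefa\int_{\R^d}e^{2i\lam\langle\eta,z\rangle}H_{n,\lam}(y+z)H_{m,\lam}(-y+z)\,dz.
\end{aligned}
\end{equation}
With $(\delta_j)$ the canonical basis and $\theta_j^\pm\eqdefa\theta(n\pm\delta_j,m\pm\delta_j,\lam)$, define
\begin{align*}
\wh\Delta\theta&\eqdefa\frac1{2|\lam|}\sum_{j=1}^d\Bigl(\sqrt{(n_j+1)(m_j+1)}\,\theta_j^++\sqrt{n_jm_j}\,\theta_j^--(n_j+m_j+1)\theta\Bigr),\\
\wh\cD_\lam\theta&\eqdefa\partial_\lam\theta+\frac1{2\lam}\sum_{j=1}^d\Bigl(\theta+\sqrt{n_jm_j}\,\theta_j^--\sqrt{(n_j+1)(m_j+1)}\,\theta_j^+\Bigr),\\
\wh\Sigma_0\theta&\eqdefa\lam^{-1}\bigl(\theta(n,m,\lam)-(-1)^{|n+m|}\theta(m,n,-\lam)\bigr).
\end{align*}

\begin{theorem}[\cite{BCD}]\label{thBCD}
The map $\cF_\HH$ is a topological isomorphism from $\cS(\HH^d)$ onto the space of functions $\theta$, smooth in $\lam$, such that $\wh\Delta^r\theta$, $\wh\cD_\lam^r\theta$ and $\wh\Sigma_0\wh\cD_\lam^r\theta$ are bounded and rapidly decreasing in $|\lam|(|n+m|+d)+|m-n|$ for all $r\in\N$.
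\end{theorem}

When a compact group acts, one may ask for a description by ordinary smoothness. Let $(G,K)$ be a \emph{Gelfand pair of polynomial growth}, as in \cite{ADR4}. This means that $G$ is a Lie group of polynomial growth, $K$ is a compact subgroup, $M=G/K$ is connected, and the algebra $\DD$ of invariant differential operators on $M$ is commutative. Fix symmetric generators $D_1,\dots,D_\ell$ of $\DD$. Their eigenvalues identify the bounded spherical functions with a closed set $\Sigma\subset\R^\ell$. To $\xi\in\Sigma$ corresponds an irreducible unitary representation $\pi_\xi$ with a unit $K$-fixed vector $e_\xi$, and the Fourier transform on $M$ is
$$\wh f(\xi)\eqdefa\pi_\xi(f)e_\xi.$$
If $f$ is $K$-invariant, this is $e_\xi$ times the spherical transform of $f$. The following extension of Hulanicki's theorem \cite{Hu} is known.

\begin{theorem}[{\cite[Proposition 4.2.1]{Mar}, see \cite[Section 5]{ADR4}}]\label{thMar}
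There is a continuous linear map $F\mapsto\kappa_F$ from $\cS(\R^\ell)$ to $\cS(M)^K$ such that $\wh\kappa_F(\xi)=F(\xi)e_\xi$.
\end{theorem}

The \emph{Schwartz correspondence} asserts that this map is onto. On the Heisenberg group, after a description by difference operators in \cite{BJR}, it was proved by Astengo, Di Blasio and Ricci \cite{ADR1,ADR2}. Fischer, Ricci and Yakimova conjectured it for all pairs $(K\ltimes N,K)$. They proved it for several families \cite{FRY1,FRY2}, and in the preprint \cite{FRY3} when $K$ acts irreducibly on $\fn/[\fn,\fn]$. The problem for general pairs of polynomial growth is posed in \cite{ADR4}, where compact pairs are treated. The strong Gelfand pairs of the motion groups of $\C^2$, $\R^3$ and $\R^4$ are treated in \cite{ADR5,ADR6}. As for functions that are not invariant, those of a fixed angular type on $\HH^1$ are described in \cite{ADR3}, with an application to general Schwartz functions on $\HH^1$. See also \cite{Th} for a description through $U(d)$-types.

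\section{Main results}

We begin with an isomorphism theorem for the whole Schwartz class of an arbitrary nilpotent group. Fix an inner product on $\fn$ and an orthonormal basis $(X_i)$ adapted to the descending central series. Put $\cL\eqdefa-\sum X_i^2$, and let $E_T(\pi)$ be the spectral projector of $\pi(\cL)$ on $[0,T]$. The role of polynomials is played by the fields $\wh u(\pi)=\pi(u)$, with $u$ in the enveloping algebra $U(\fn)$. We write $\|\theta\|_\infty$ for the essential supremum of $\|\theta(\pi)\|$ with respect to the Plancherel measure.

\begin{definition}
For $\gamma\geq1$, let $\cS_\gamma(\wh N)$ be the space of measurable fields of operators $\theta$ for which all the norms
$$\|\theta\|_{(p)}\eqdefa\|\theta\|_\infty+\sup_{T\geq2}T^pe_T(\theta)\with e_T(\theta)\eqdefa\inf_{\deg u\leq T^\gamma}\|\theta-\wh uE_T\|_\infty$$
are finite.
\end{definition}

\begin{theorem}\label{thN}
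Let $N$ be any connected and simply connected nilpotent Lie group. For all large enough $\gamma$, the Fourier transform is a topological isomorphism from $\cS(N)$ onto $\cS_\gamma(\wh N)$.
\end{theorem}

No condition on the singular part of $\wh N$ is needed. On $\HH^d$ we can be more explicit. Attach to $\wh w$ the quantities
$$x_j\eqdefa|\lam|(n_j+m_j+1),\quad k\eqdefa(\sgn\lam)(m-n),\quad c_j\eqdefa\Bigl((2|\lam|)^{|k_j|}\frac{\max(n_j,m_j)!}{\min(n_j,m_j)!}\Bigr)^{\frac12},$$
and, for $q\in\N$,
$$\omega_q(\wh w)\eqdefa(\sgn\lam)^{|n+m|}\prod_{|k_j|\leq4q}c_j\prod_{|k_j|>4q}x_j^q.$$
For a function $F$ on $\R^d\times\Z^d\times\R$ of class $C^q$ in $(x,\lam)$, put
$$\|F\|_{q,p}\eqdefa\max_{|\alpha|\leq q}\ \sup\,(1+|x|+|k|+|\lam|)^p\,|\partial_{x,\lam}^\alpha F|.$$

\begin{theorem}\label{thH}
A function $\theta$ on $\wt\HH^d$ belongs to $\cF_\HH(\cS(\HH^d))$ if and only if, for all $q$ and $p$, it can be written
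$$\theta(\wh w)=\omega_q(\wh w)F(x,k,\lam)\with\|F\|_{q,p}<\infty.$$
The infima of $\|F\|_{q,p}$ over such $F$ define the topology of the range.
\end{theorem}

Functions of $(x,m-n,\lam)$ supported in $\{m=n\}$, or away from the hyperplanes $x_j=0$, are the examples given in \cite{BCD}. Theorem \ref{thH} shows that, with the factor $\omega_q$, this construction yields the entire range. For $d=1$ and fixed $k$, a description of this kind is in \cite{ADR3}.

We now come to our principal result. Let $(G,K)$ be a Gelfand pair of polynomial growth, and let $\cU\simeq U(\fg)/U(\fg)\fk$ be the space of distributions on $M$ supported at the base point. For $\tau\in\wh K$, a subscript $\tau$ denotes the isotypic component. By Hilbert's finiteness theorem, $\cU_\tau$ is generated over $\DD\simeq\cU^K$ by finitely many elements $u_1,\dots,u_s$.

\begin{theorem}\label{thG}
For every Gelfand pair of polynomial growth and every $\tau\in\wh K$, the Fourier transform is a topological isomorphism from $\cS(M)_\tau$ onto the space of fields
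$$\xi\in\Sigma\longmapsto\sum_{i=1}^sF_i(\xi)\,\wh u_i(\xi)\with F_i\in\cS(\R^\ell),$$
endowed with the quotient topology. In particular, the Schwartz correspondence holds for every Gelfand pair of polynomial growth.
\end{theorem}

The proof uses no classification. It covers all nilpotent pairs, and the strong pairs of $SO(n)\ltimes\R^n$, $U(n)\ltimes\C^n$ and $U(n)\ltimes\HH^n$ for all $n$, since these are Gelfand pairs for the group $K\ltimes G$. Note that, unlike the first two theorems, it treats one type $\tau$ at a time. Transposition gives the following statement on distributions, where $\check g(x)\eqdefa g(x^{-1})$.

\begin{corollary}
The formula $\langle\wh S,\wh g\rangle\eqdefa\langle S,\check g\rangle$ extends the Fourier transform to a bijection from $\cS'(N)$ onto the dual of $\cS_\gamma(\wh N)$. For a Gelfand pair of polynomial growth, the $K$-invariant tempered distributions on $M$ correspond bijectively to the elements of $\cS'(\R^\ell)$ that annihilate all Schwartz functions vanishing on $\Sigma$.
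\end{corollary}

The passage from approximation to smoothness rests on an extension theorem for unions of many semialgebraic sets.

\begin{theorem}\label{thE}
Let $(X_a)_{a\in\R^p}$ be a family of compact subsets of $\R^\ell$ whose total space is semialgebraic over $\Q$. For each $k$ there is $C$ with the following property. Let $H\geq2$, and let $X$ be any union of sets $X_a$ with $a\in\Z^p$ and $|a|\leq H$. Then each polynomial $Q$ of degree at most $H$ coincides on $X$ with some $F\in C_c^\infty(\R^\ell)$ such that
$$\|F\|_{C^k}\leq H^C\sup_X|Q|.$$
\end{theorem}

The link between Markov inequalities and smooth extension is due to Paw\l ucki and Ple\'sniak \cite{PP}. For one fixed set, the statement follows from the composite function theorem \cite{BM} and the tangential Markov inequality \cite{BLMT}. What matters here is the uniformity in $X$.

Theorems \ref{thN} and \ref{thH} are proved in Sections \ref{sN} and \ref{sH}. Section \ref{sE} contains the proof of Theorem \ref{thE}, and Section \ref{sG} that of Theorem \ref{thG}. The appendix collects the tools that we use. The letters $c$ and $C$ denote positive constants that may change from line to line.

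\section{The range of the Schwartz class on a nilpotent group}\label{sN}

\subsection{Decay provides approximation}
Entire vectors for nilpotent groups were studied by Goodman \cite{Go}. We need an estimate that is uniform in the representation.

\begin{lemma}\label{words}
There are $C,\e>0$ such that, for every unitary representation $\pi$ of $N$, every $T\geq1$ and every word $w$ of length $j\geq1$ in the $X_i$,
$$\|\pi(w)E_T(\pi)\|\leq(CTj^{1-\e})^j.$$
\end{lemma}

\begin{proof}
Let $s$ be the step and $\e\eqdefa3^{-s}$. The depth of $X_i$ is the largest $a$ such that $X_i$ lies in the $a$-th term of the descending central series. Put $\gamma_a\eqdefa1-\e3^a\geq0$. Then
\begin{align}
1+\gamma_{c'}&\leq\gamma_a+\gamma_c&&\hbox{if }c'\geq a+c,\label{g1}\\
1+\gamma_e+\gamma_{c'}&\leq\gamma_a+\gamma_b+\gamma_c&&\hbox{if }a,b\leq c<c'.\label{g2}
\end{align}
Fix $j$ and $B\geq T$. Give a letter of depth $a$ the cost $Bj^{\gamma_a}$, and let $|w|$ be the product of the costs of the letters of $w$. We prove $\|\pi(w)E_T\|\leq|w|$ for words of length at most $j$, by induction on the length. The lengths $0$ and $1$ are clear.

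Move two letters $X,X'$ of least depth to the front of $w$. By \eqref{g1}, we obtain $XX'w'$ plus a combination, with bounded coefficients, of $O(j)$ shorter words of cost at most $|w|/(Bj)$. Nelson's inequality $\|\pi(XX')v\|\leq C\|\pi(1+\cL)v\|$ (see \cite[Section 6]{Ne}) gives
$$\|\pi(XX'w')E_T\|\leq CT\|\pi(w')E_T\|+C\|\pi([\cL,w'])E_T\|.$$
By \eqref{g2}, $[\cL,w']$ is again a combination of $O(j)$ words shorter than $w$, of cost at most $|w|/(Bj)$. Hence $\|\pi(w)E_T\|\leq C(B^{-1}+TB^{-2})|w|$, and it suffices to take for $B$ a large multiple of $T$.
\end{proof}

If $X\in\fn$ and $|X|\leq T$, we get $\|\pi(X)^jE_T\|/j!\leq(CT^2j^{-\e})^j$. So there is $\gamma_0\geq1$ such that, for $T\geq2$,
\begin{equation}\label{taylor}
\Bigl\|\Bigl(\pi(\exp X)-\sum_{j\leq T^{\gamma_0}}\frac{\pi(X)^j}{j!}\Bigr)E_T\Bigr\|\leq2^{1-T}.
\end{equation}
Let $f\in\cS(N)$. Integrate \eqref{taylor} against $f(\exp X)$ over $|X|\leq T$. The integral of $|f|$ over the complement decays rapidly, and $\|\wh f(1-E_T)\|_\infty\leq T^{-p}\|\cL^pf\|_{L^1}$. Thus the Fourier transform maps $\cS(N)$ continuously into $\cS_\gamma(\wh N)$ for $\gamma\geq\gamma_0$.

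\subsection{Approximation provides decay}
Fix an even function $0\leq\chi\leq1$ of Gevrey class $2$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $m(t)\eqdefa\chi(t/\sqrt T)$, and let $\kappa_T$ be the convolution kernel of $m(\sqrt\cL)$. Denote by $|x|$ the Riemannian distance to the identity.

\begin{lemma}\label{tail}
Let $n\geq T\geq2$ and $g=u\star\kappa_T$ with $\deg u\leq n$. For $R\geq Cn^3$,
$$\|g\|_{L^2(|x|>R)}\leq e^{-c\sqrt R}\|g\|_{L^2}.$$
\end{lemma}

\begin{proof}
In exponential coordinates, $u$ is the sum of the symmetrized monomials $X^\alpha$ with coefficients $\langle u,x^\alpha\rangle/\alpha!$. Put $|u|\eqdefa\sum_\alpha|\langle u,x^\alpha\rangle|$. Summing Lemma \ref{words} over dyadic spectral intervals gives $\|\wh u(1+\wh\cL)^{-n-1}\|_\infty\leq n^{Cn}|u|$. Also, the kernel of $(1+\cL)^{-C}$ is in $L^2$ for large $C$.

For $R\geq1$, define $m_R$ by $\wh m_R(\sigma)=(1-\chi(\sigma/R))\wh m(\sigma)$. By the finite propagation speed of $\cos(\sigma\sqrt\cL)$, the kernels of $m(\sqrt\cL)$ and $m_R(\sqrt\cL)$ agree for $|x|>R$. The Gevrey bounds $|\chi^{(j)}|\leq C^{j+1}j!^2$ and $|\wh\chi^{(j)}(\sigma)|\leq C^{j+1}e^{-c\sqrt{|\sigma|}}$ give $(1+t^2)^{n+C}|m_R(t)|\leq n^{Cn}e^{-c\sqrt R}$. Therefore
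\begin{equation}\label{tail1}
\|g\|_{L^2(|x|>R)}\leq n^{Cn}e^{-c\sqrt R}|u|.
\end{equation}

It remains to bound $|u|$. Every polynomial $P$ on $N$ is annihilated by a power of $\cL$, so the compactly supported wave kernel acts on $P$ by a finite Taylor series in $\sigma$. Integrating against $\wh m$, and using $m=1$ near $0$, we get $\int\kappa_TP=P(e)$. Hence $\langle u,x^\alpha\rangle=\int x^\alpha g$, and $|u|\leq\|(2+|x|)^{Cn}g\|_{L^2}$. Split this norm at $|x|=C'n^3$, with $C'$ large, and apply \eqref{tail1} on dyadic shells. This gives $|u|\leq n^{Cn}\|g\|_{L^2}+\frac12|u|$. Inserting it in \eqref{tail1} proves the lemma.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thN}]
Let $\theta\in\cS_\gamma(\wh N)$. For $T=2^i\geq8$, let $u_i$ realize $e_T(\theta)$, and put $f_i\eqdefa u_i\star\kappa_T$. Since $\|\theta(1-E_T)\|_\infty\leq e_T(\theta)$, we have
$$\|\theta-\wh f_i\|_\infty\leq e_T(\theta)+e_{T/4}(\theta).$$
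If $\wh g=\wh gE_{2T}$, then $g=g\star\kappa_{8T}$, so that $\|g\|_{L^2}\leq T^C\|\wh g\|_\infty$. Thus $\|f_i\|_{L^2}\leq T^C\|\theta\|_\infty$, while $\|\cL^p(f_{i+1}-f_i)\|_{L^2}$ decays faster than any power of $T$. By Lemma \ref{tail}, applied to $f_i$ and $f_{i+1}$ outside a ball of radius $CT^{3\gamma}$, so does $\|(1+|x|)^p(f_{i+1}-f_i)\|_{L^2}$. These two families of seminorms define the topology of $\cS(N)$, by ellipticity and integration by parts. So $(f_i)$ converges in $\cS(N)$ to some $f$ with $\wh f=\theta$, and each seminorm of $f$ is controlled by one of the $\|\theta\|_{(p)}$.
\end{proof}

\section{The range of the Schwartz class on the Heisenberg group}\label{sH}

\subsection{Some properties of Laguerre functions}
In this subsection $d=1$. We write $\kappa=|k|$, $\nu=\min(n,m)$ and $t_\nu=(2\nu+\kappa+1)^{-1}$. The points $(x,\lam)$ then fill the fan $\{\lam=\pm t_\nu x,\ x>0,\ \nu\in\N\}$, and
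$$c_1=x^{\kappa/2}\sigma_\kappa(\lam/x)\with\sigma_\kappa(t)\eqdefa\prod_{i=1}^\kappa\bigl(1+(2i-\kappa-1)t\bigr)^{\frac12}.$$
We also define $\rho_\kappa$ by $\sqrt{(1+t)^2-\kappa^2t^2}=1+t+t^2\rho_\kappa(t)$.

For $\kappa\geq1$, both $\sigma_\kappa$ and $\rho_\kappa$ are holomorphic for $|t|<(4\kappa)^{-2}$. They are $O(\kappa^2)$ on that disc and at all the points $\pm t_\nu$. Moreover, those points that satisfy $|t|\geq(8\kappa)^{-2}$ are $c\kappa^{-4}$ apart. Using a cutoff near $0$ and one bump function at each remaining point, we get smooth functions $\wt\sigma_\kappa$ and $\wt\rho_\kappa$, supported in $[-1,1]$, that agree with $\sigma_\kappa$ and $\rho_\kappa$ at all $\pm t_\nu$ and satisfy
\begin{equation}\label{interp}
\|\wt\sigma_\kappa\|_{C^r}+\|\wt\rho_\kappa\|_{C^r}\leq C_r\kappa^{4r+2}.
\end{equation}

The classical expression of $\cW$ by Laguerre polynomials reads, for $y+i\eta=|Y|e^{i\varphi}$,
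\begin{equation}\label{WL}
\begin{gathered}
(\sgn\lam)^{n+m}\cW(\wh w,Y)=\pm e^{-ik\varphi}\,l_\nu^\kappa(2|\lam||Y|^2),\\
l_\nu^\kappa(t)\eqdefa\Bigl(\frac{\nu!\,t^\kappa}{(\nu+\kappa)!}\Bigr)^{\frac12}e^{-t/2}L_\nu^{(\kappa)}(t),
\end{gathered}
\end{equation}
where the sign depends only on $k$.

\begin{lemma}\label{laguerre}
For each $q$ there are a constant $C$ and functions $B_\kappa\in C^q(\R^2)$ such that $l_\nu^\kappa(2|\lam|)=|\omega_q|B_\kappa(x,\lam)$ on the fan, and
$$|\partial^\alpha B_\kappa(x,\lam)|\leq C(1+\kappa+|x|+|\lam|)^C\quad\hbox{for }|\alpha|\leq q.$$
\end{lemma}

\begin{proof}
Computing the residue of $e^u(u-|\lam|)^\nu(u+|\lam|)^{-\nu-\kappa-1}$, we find $l_\nu^\kappa(2|\lam|)=c_1g_\kappa(x,\lam)$, where, for any $R>|\lam|$,
$$g_\kappa(x,\lam)\eqdefa\frac1{2i\pi}\oint_{|u|=R}\exp\Bigl(u-\frac x\lam\operatorname{artanh}\frac\lam u\Bigr)\Bigl(1-\frac{\lam^2}{u^2}\Bigr)^{-\frac{\kappa+1}2}\frac{du}{u^{\kappa+1}}.$$
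This is an entire function of $(x,\lam)$. Put $h(x)\eqdefa c(1+\kappa+x)^{-2}$ with $c$ small. We construct $B_\kappa$ on three regions that cover the fan.

Suppose $|x|,|\lam|<1/8$. Taking $R=1$ gives $|g_\kappa|\leq C(16/15)^{\kappa/2}$ on the complex bidisc of radius $1/4$. For $\kappa\leq4q$, take $B_\kappa=g_\kappa$. For $\kappa>4q$, multiply $g_\kappa$ by $x^{\kappa/2-q}\wt\sigma_\kappa(\lam/x)$, extended by zero to $x\leq0$. This factor is smooth off the origin and homogeneous of degree greater than $q$. Its $C^q$ norm on the region is $O(\kappa^C8^{-\kappa/2})$.

Suppose $x>1/16$ and $|\lam|<h(x)$. For real $x_0>1/16$ and complex $(x,\lam)$ with $|x-x_0|,|\lam|\leq2h(x_0)$, take $R=\sqrt{x_0}$. As $u-x_0/u$ is purely imaginary, we get $|g_\kappa|\leq Cx_0^{-\kappa/2}$. So $x^{\kappa/2}\sigma_\kappa(\lam/x)g_\kappa$ is bounded. Divide it by $x^q$ if $\kappa>4q$, and by $c_1$ otherwise, and apply Cauchy's inequalities.

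Suppose $x>1/16$ and $|\lam|>h(x)/2$. The three-term formula for $\partial_\lam\cW$ in \cite[Section 3]{BCD} and the bound $|\cW|\leq1$ give $|\partial_\lam^i[l_\nu^\kappa(2|\lam|)]|\leq C_i(t_\nu|\lam|)^{-i}$. Regard $l_\nu^\kappa(2|\lam|)/|\omega_q|$ as a function of $\lam$ alone, multiply it by $\chi(2(x/|\lam|-1/t_\nu))$, and sum over $\nu$. The supports are disjoint, and $\nu$ and $1/|\lam|$ are polynomially bounded on them.

The three functions are glued by cutoffs with polynomially bounded derivatives.
\end{proof}

\subsection{Proof of Theorem \ref{thH}}
The function $\cW$ is a product over the $d$ coordinates. Apply \eqref{WL} and Lemma \ref{laguerre} to each factor, at the point $|Y_j|^2(x_j,\lam)$. The weights are homogeneous, of degree between $0$ and $2q$. So \eqref{FH} gives $\cF_\HH f=\omega_qF_f$, where $\|F_f\|_{q,-C}$ is controlled by a Schwartz seminorm of $f$, and $C$ depends only on $q$ and $d$.

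Next, multiplication of $\cF_\HH f$ by $\lam$, $k_j$ or $x_j$ corresponds to a differential operator with polynomial coefficients. Up to constants, these are $\partial_s$, the angular derivative in $Y_j$, and the sum of the left and right invariant sub-Laplacians in $(Y_j,s)$. Hence $(1+|x|^2+|k|^2+\lam^2)^r\cF_\HH f=\cF_\HH g$ with $g\in\cS(\HH^d)$. Dividing $F_g$ by this polynomial, for large $r$, proves necessity, with continuity.

Conversely, fix $r$, take $q=2r+2$, and let $\theta=\omega_qF$. Put $J(k)\eqdefa\{j:|k_j|>4q\}$ and write
\begin{equation}\label{thetaTheta}
\theta=(\sgn\lam)^{|n+m|}\Bigl(\prod_{j\notin J}c_j\Bigr)\Theta\with\Theta\eqdefa F\prod_{j\in J}x_j^q.
\end{equation}
Set $\Theta_j^\pm\eqdefa\Theta(x\pm2\lam\delta_j,k,\lam)$. For $j\notin J$, put $\beta_j=|k_j|+1$ and $b_j^\pm=0$. For $j\in J$, put $\beta_j=1$ and $b_j^\pm=x_j^{-1}\wt\rho_{|k_j|}(\pm\lam/x_j)$.

The coefficients $2|\lam|\sqrt{(n_j+1)(m_j+1)}$ and $2|\lam|\sqrt{n_jm_j}$ are equal to $((x_j\pm|\lam|)^2-k_j^2\lam^2)^{1/2}$. Conjugation by $c_j$ turns them into $x_j\pm(|k_j|+1)|\lam|$. It follows that, for both signs of $\lam$, the operators $\wh\Delta$ and $\wh\cD_\lam$ replace $\Theta$ in \eqref{thetaTheta} by, respectively,
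\begin{gather*}
\sum_j\Bigl(x_j\frac{\Theta_j^++\Theta_j^--2\Theta}{4\lam^2}+\beta_j\frac{\Theta_j^+-\Theta_j^-}{4\lam}+\frac{b_j^+\Theta_j^++b_j^-\Theta_j^-}4\Bigr),\\
\partial_\lam\Theta-\sum_j\Bigl(x_j\frac{\Theta_j^+-\Theta_j^--4\lam\partial_{x_j}\Theta}{4\lam^2}+\beta_j\frac{\Theta_j^++\Theta_j^--2\Theta}{4\lam}+\frac{b_j^+\Theta_j^+-b_j^-\Theta_j^-}4\Bigr).
\end{gather*}
The operator $\wh\Sigma_0$ replaces it by $(\Theta(x,k,\lam)-\Theta(x,k,-\lam))/\lam$.

Say that $\Theta$ has order $i$ if it is $C^i$ and its derivatives of order less than $i$ vanish on $\{x_j=\lam=0\}$ for $j\in J$. The function in \eqref{thetaTheta} has order $q$. By Taylor's formula, the quotients by powers of $\lam$ above are averages of derivatives of $\Theta$ of order at most two, at the points $(x+t\lam\delta_j,k,\lam)$ with $|t|\leq2$. The $b_j^\pm$ are homogeneous of degree $-1$ in $(x_j,\lam)$ and smooth off the origin. So both displayed operators map order $i$ to order $i-2$. By \eqref{interp}, they are bounded from $\|\cdot\|_{i,p+C}$ to $\|\cdot\|_{i-2,p}$.

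After $r$ steps we may still apply $\wh\Sigma_0$, which costs one derivative. Since $c_j\leq(1+x_j)^{2q}$ for $j\notin J$, and $p$ is arbitrary, all the seminorms in Theorem \ref{thBCD} are controlled. Smoothness in $\lam$ holds because $q$ is arbitrarily large.\qed

\section{Smooth extension of polynomials}\label{sE}

This section is devoted to Theorem \ref{thE}. We may assume that $Q$ is real. A set or a map is called \emph{definable} if it is semialgebraic over $\Q$. All our uniform bounds come from one observation.

\begin{lemma}\label{liouville}
If $g$ is a real-valued definable function, there is $C$ such that $|g(a)|\leq(2+|a|)^C$ at all integer points of its domain.
\end{lemma}

\begin{proof}
The graph is given by sign conditions on finitely many $P_i(a,t)$ with integer coefficients. Its fibre over $a$ is not open, so $g(a)$ is a root of some $P_i(a,\cdot)\neq0$. The leading coefficient of that polynomial is a nonzero integer, and Cauchy's bound for the roots applies.
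\end{proof}

\subsection{Charts and a Markov inequality}
\begin{lemma}\label{charts}
There are integers $m$, $D$, $C$ and a definable family of maps $(\phi_b)$ as follows. Put $I\eqdefa[-1,1]^m$. For $a\in\Z^p$ with $|a|\leq H$, the set $X_a$ is a union of sets $\phi_b(I)$, with $b$ an integer point and $|b|\leq H^C$. Each such $\phi_b$ maps $(-2,2)^m$ into $X_a$. It consists of the first $\ell$ components of a holomorphic map $z(y)$ from the polydisc of radius $2$ to $\C^m$, real at real points. This map solves $m$ real polynomial equations $g(y,z)=0$ of degree at most $D$, with $\partial_zg(y,z(y))$ invertible.
\end{lemma}

\begin{proof}
Over any real closed field, a closed bounded semialgebraic set is a finite union of sets $\{g_1\geq0,\dots,g_r\geq0\}$ (see \cite[Theorem 2.7.2]{BCR}). Each is the projection of the bounded algebraic set $\{g_i=t_i^2\}$. Apply Hironaka's resolution, repeat on the singular locus, and take a disjoint union. The given set is then the projection of a bounded algebraic set that is defined, near each point, by polynomials with independent differentials taken from a finite list.

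For given ambient dimension $m$ and degree bound $D$, this is a first-order property of $a$. By the compactness theorem of logic, one pair $(m,D)$ works for all $a$. Definable choice yields a definable family of such sets $M_a\subset\R^m$.

As $M_a$ is compact, there is $\kappa$ such that $M_a\subset B(0,\kappa)$ and each point has local equations valid at distance $1/\kappa$, with coefficients at most $\kappa$ and a maximal Jacobian minor at least $1$ in modulus. Lemma \ref{liouville} allows us to take $\kappa\leq H^C$. Let $j$ be a large fixed power of $\lceil H\rceil$. In each cube $j^{-1}(\nu+[0,1]^m)$, $\nu\in\Z^m$, that meets $M_a$, choose definably a point $z^0$ of $M_a$ and such equations. Complete them by $z_i=z_i^0+y_i/j$ for the coordinates outside the minor. The holomorphic implicit function theorem gives $z(y)$, and $z(I)$ contains the part of $M_a$ in the cube. Take $b=(a,j,\nu)$.
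\end{proof}

Replacing $H$ by a power, we have $X=\bigcup_{b\in B}\phi_b(I)$, where $B$ consists of integer points of size at most $H$. Put
$$[F]_r\eqdefa\max_{b\in B}\|F\circ\phi_b\|_{C^r(I)}.$$
By Lemma \ref{liouville}, $[F]_r\leq H^C\|F\|_{C^r}$. The next lemma is a uniform tangential Markov inequality. For the use of valency in such estimates, see \cite{RY}.

\begin{lemma}\label{markov}
If $\deg Q\leq H$, then $[Q]_r\leq C_rH^r\sup_X|Q|$.
\end{lemma}

\begin{proof}
Let $\sup_X|Q|\leq1$. For $y\in I$ and a real unit vector $e$, put $g(t)\eqdefa Q(\phi_b(y+te))$ on the unit disc. We may assume that $g$ is not constant. By B\'ezout's bound on isolated solutions, it takes each value at most $CH$ times. Let $A\eqdefa\max_{|t|=1/2}\log^+|g|$ and $v\eqdefa\min(\log^+|g|,A)$. Since $|g|\leq1$ on the real diameter, $v$ takes both values $0$ and $A$ on each circle of radius between $1/2$ and $1$. Hence
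$$cA^2\leq\iint|\nabla v|^2\leq\iint_{1<|g|<e^A}|g'/g|^2\leq CHA.$$
So $A\leq CH$. The two-constants theorem in the half-discs gives $\log|g(t)|\leq CH|\operatorname{Im}t|$ for $|t|\leq1/4$. Cauchy's inequalities at radius $1/(4H)$ and polarization complete the proof.
\end{proof}

\subsection{Extension with finitely many derivatives}
Say that $F$ is \emph{$k$-flat along $X$ at $x$} if $F(x')=o(|x'-x|^k)$ as $x'\to x$ in $X$, with $F(x)=0$ if $x\in X$. The induction below follows the scheme of Bierstone, Milman and Paw\l ucki \cite{BMP}.

\begin{proposition}\label{finite}
Let $(Z_c)$ be a definable family of compact subsets of $\R^\ell$, and $k\in\N$. There are $r$ and $C$ as follows. If $Z$ is a union of sets $Z_c$ with $c$ an integer point and $|c|\leq H$, and if $F\in C^\infty(\R^\ell)$, then there is $V\in C^k(\R^\ell)$ such that $\|V\|_{C^k}\leq H^C[F]_r$ and $F-V$ is $k$-flat along $X$ at each point of $Z$.
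\end{proposition}

\begin{proof}
We argue by induction on $d=\max\dim Z_c$, for all families and all $k$ at once. If the sets are empty, take $V=0$.

\emph{Step 1: a linear system.} By cell decomposition, we may assume that each $Z_c$ of dimension $d$ is, after a permutation of coordinates, the closure of the graph $\Lambda_c$ of a continuous map $h_c$ on an open set $U\subset\R^d$. Fix such a $c$, and denote the point $(u,h_c(u)+v)$ by $[u,v]$. Let $\cP$ be the space of polynomials in $v$ of degree at most $k$, and $\mu\eqdefa\dim\cP$.

Let $U_b$ be the set of $u$ with $[u,0]\in\phi_b(I)$. For $u\in U_b$ and $0<s<1$, let $I_b(u,s)$ be the nonempty compact set of $y\in I$ such that $\phi_b(y)=[u,v(y)]$ with $|v(y)|\leq s$. Define
$$R_b(u)\eqdefa\Bigl\{P\in\cP:\ \max_{y\in I_b(u,s)}|P(v(y))|=o(s^k)\hbox{ as }s\to0\Bigr\}.$$
Let $\eta_b(u,s)$ be the maximum of $\min(1,s^{-k}|P(v(y))|)$ over $y\in I_b(u,s)$ and the unit ball of $R_b(u)$. It tends to $0$ with $s$.

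For each $P$, choose definably a point of $I_b(u,s)$ where $|P(v(y))|$ is maximal. This gives an arc, parametrized by $s$. The space $R_b(u)$ is the intersection of the spaces of polynomials that are $o(s^k)$ along these arcs, and $\mu$ arcs suffice. Choose them definably and call them $\gamma_{b,i}(u,s)$.

By \eqref{puiseux} in the appendix, there is a fixed $q$ such that $\gamma_{b,i}(u,s^q)$ and $\eta_b(u,s^q)$ are analytic up to $s=0$, for $u$ outside a set of dimension less than $d$. For such $u$, put
$$A_b(u)F\eqdefa\Bigl(\partial_s^j\bigl[F\circ\phi_b(\gamma_{b,i}(u,s^q))\bigr]_{s=0}\Bigr)_{i\leq\mu,\ j\leq qk}.$$
This vector depends only on the Taylor polynomial $T_uF\in\cP$ of $v\mapsto F([u,v])$, and the kernel of $A_b(u)$ on $\cP$ is $R_b(u)$. For $\mathbf b=(b_1,\dots,b_\mu)$, let $A_{\mathbf b}\eqdefa(A_{b_1},\dots,A_{b_\mu})$, and let $A_{\mathbf b}^+$ be the pseudo-inverse of its restriction to $\cP$. Set $r_0\eqdefa qk+k$.

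\emph{Step 2: the exceptional set.} Call a point $[u,0]$ regular for $(c,\mathbf b)$ if the following holds near it:
\begin{itemize}
\item $Z_c$ coincides with $\Lambda_c$, and each $U_{b_j}$ is either everything or empty;
\item the maps $h_c$, $A_{\mathbf b}^+$, $\gamma_{b_j,i}(u,s^q)$ and $\eta_{b_j}(u,s^q)$, whenever the relevant $U_{b_j}$ are not empty, are defined and of class $C^{r_0+1}$, up to $s=0$.
\end{itemize}
The other points of $Z_c$ form a compact set of dimension less than $d$. So does $Z_c\cap\overline{Z_{c'}\setminus Z_c}$, by the frontier inequality. Let $Z'$ be the union of all these pieces, for $\mathbf b\in B^\mu$ and for the $c,c'$ occurring in $Z$, and of the $Z_c$ of lower dimension. The pieces belong to one definable family, and their parameters are integer points of size $O(H)$.

Apply the induction hypothesis to $Z'$, with an order $t>r_0$ to be fixed later. We get $V'\in C^t$. Put $F_1\eqdefa F-V'$. Then $[F_1]_t\leq H^{C_t}[F]_r$ for some $r\geq t$, and the derivatives of $F_1\circ\phi_b$ up to order $t$ vanish on $I\cap\phi_b^{-1}(Z')$.

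Let $Z''$ be a piece of $Z'$. On the compact set of $y\in I$ at distance at least $1/j$ from $I\cap\phi_b^{-1}(Z'')$, the function $\dist(\phi_b(y),Z'')$ has a positive minimum. By Lemma \ref{liouville}, with the integer $j$ as an additional parameter, this minimum is at least $(Hj)^{-C_0}$. Put $\delta(x)\eqdefa\min(1,\dist(x,Z'))$. Taylor's formula on $I$ now gives
\begin{equation}\label{flat}
|\partial^\alpha(F_1\circ\phi_b)(y)|\leq H^{C_t}\,\delta(\phi_b(y))^{(t-r_0)/C_0}\,[F]_r\quad\hbox{for }|\alpha|\leq r_0,
\end{equation}
where $C_0$ does not depend on $t$.

\emph{Step 3: local solutions.} Let $x=[u_0,0]\in\Lambda_c\setminus Z'$. The points of $Z_c$ at distance at least $1/j$ from a given piece form a compact set. Apply Lemma \ref{liouville} again, with $j=\lceil1/\delta(x)\rceil$. We find $C_1$, independent of $t$, such that the following holds with $\rho(x)\eqdefa(\delta(x)/H)^{C_1}$. First, $Z\cap B(x,\rho)\subset\Lambda_c$. Second, for $|u-u_0|<\rho$, the point $[u,0]$ is within $\delta(x)$ of $x$ and is regular for every $\mathbf b$. Third, the derivatives listed in Step 2, taken at $s=0$, are bounded there by $1/\rho$.

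If $x\notin X$, no $U_b$ meets this ball, and we put $W_x=0$. Otherwise, consider only those $b$ for which $u_0\in U_b$. Each $A_{\mathbf b}$ has constant rank on the ball, since $A^+_{\mathbf b}A_{\mathbf b}$ is a continuous projector. Choose $\mathbf b$ of maximal rank. Then $\ker A_{\mathbf b}(u)=\bigcap_bR_b(u)$ on the whole ball. Define
$$W_x([u,\cdot])\eqdefa A_{\mathbf b}^+(u)A_{\mathbf b}(u)F_1\in\cP.$$
The polynomial $T_uF_1-W_x([u,\cdot])$ belongs to all the $R_b(u)$. Also $\eta_b(u,s)\to0$ locally uniformly in $u$, and $B$ is finite. Therefore $F_1-W_x$ is $k$-flat along $X$ at each point of $Z\cap B(x,\rho)$. Finally $\phi_b(\gamma_{b,i}(u,0))=[u,0]$, so \eqref{flat} and the chain rule give
\begin{equation}\label{local}
\|W_x\|_{C^k(B(x,\rho))}\leq H^{C_t}\,\delta(x)^{(t-r_0)/C_0-C_2}\,[F]_r,
\end{equation}
with $C_2$ independent of $t$.

\emph{Step 4: gluing.} Take a Whitney partition of unity $(\zeta_i)$ on $\R^\ell\setminus Z'$, with bounded overlap, supports of diameter a small multiple of $\rho$, and $|\partial^\alpha\zeta_i|\leq C\rho^{-|\alpha|}$. Keep the $\zeta_i$ whose support contains a point $x_i$ of $Z$, and put $W\eqdefa\sum\zeta_iW_{x_i}$. If $t$ is large, \eqref{local} shows that the derivatives of $W$ up to order $k$ are at most $H^C\delta^{k+1}[F]_r$. So $W$, extended by zero, is $C^k$ and vanishes to order $k$ on $Z'$. The function $V\eqdefa V'+W$ has the required properties.
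\end{proof}

\subsection{From finite to infinite order}
The proposition gives extensions of class $C^k$ only. To smooth them we need a uniform version of Chevalley's lemma. Consider the polynomial maps $g:\R^{2m}\to\R^m$ of degree at most $D$ with $g(0,0)=0$ and $\partial_zg(0,0)=0$. Let $\psi_g(y)$ be the first $\ell$ components of the germ of solution of $z=g(y,z)$, $z(0)=0$. Its Taylor coefficients are polynomials in $g$. All the germs $\phi_b(y_0+\cdot)-\phi_b(y_0)$ have this form.

\begin{lemma}\label{chevalley}
For each $k$ there is $k'\geq k$ as follows. For every polynomial $P$ on $\R^\ell$, there is an analytic germ $\wt P$ at $0$, with the same $k$-jet, such that for all $g$
$$P\circ\psi_g(y)=O(|y|^{k'})\quad\Longrightarrow\quad\wt P\circ\psi_g=0.$$
\end{lemma}

\begin{proof}
Otherwise, let $P_\nu$ be a counterexample for $k'=\nu$. Let $R$ be an ultrapower of $\R$ along a nonprincipal ultrafilter. It is a real closed field, and the $P_\nu$ define coefficientwise a series $P\in R[[x]]$. By Hilbert's basis theorem, the set of $g$ over $R$ with $P\circ\psi_g=0$ is defined by the vanishing of the terms of degree less than some $j_0$.

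This set is a finite union of images of open cubes by Nash maps $g_i$ (see \cite[Proposition 2.9.10]{BCR}). The series $\Psi_i(u,y)\eqdefa\psi_{g_i(u)}(y)$, expanded at the centres $u=0$, are algebraic, and $P\circ\Psi_i=0$. So for each $i$ there are formal series $h_{ij}$ with
$$P(x)=\sum_{j=1}^\ell\bigl(x_j-\Psi_{ij}(u,y)\bigr)h_{ij}(x,u,y).$$
Nested approximation, see \eqref{nested}, gives an algebraic series $\wt P(x)$ with the same $k$-jet as $P$ and with $\wt P\circ\Psi_i=0$ for all $i$. The Taylor coefficients in $y$ of $\wt P\circ\psi_{g_i(u)}$ are Nash functions of $u$ that vanish near the centre, hence on the whole cube. Thus $\wt P\circ\psi_g=0$ whenever $P\circ\psi_g=O(|y|^{j_0})$.

The series $\wt P$ is a component of the solution of a polynomial system with invertible Jacobian (see \cite[Theorem 8.4.4]{BCR}). The existence of a system of that size, whose solution has the $k$-jet of $P$ and vanishes near $0$ on all these germs $\psi_g$, is a first-order property of finitely many coefficients of $P$. By \L o\'s's theorem it holds for some $P_\nu$ with $\nu\geq j_0$. This is a contradiction.
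\end{proof}

\begin{proof}[Proof of Theorem \ref{thE}]
We may assume $\sup_X|Q|=1$. Proposition \ref{finite} with $Z=X$, together with Lemma \ref{markov}, gives $V\in C^{k'}$ with $V=Q$ on $X$ and $\|V\|_{C^{k'}}\leq H^C$. At $x\in X$, apply Lemma \ref{chevalley} to the Taylor polynomial of order $k'$ of $Q-V$. We get an analytic germ $\wt P$ with the $k$-jet of $Q-V$, such that $\wt P\circ\phi_b$ vanishes near $I\cap\phi_b^{-1}(x)$ for all $b$. By compactness, $\wt P$ vanishes on $X$ near $x$.

So, at every point, the $k$-jet of $Q-V$ is that of a smooth function vanishing on $X$. By Whitney's spectral theorem, see \eqref{whitney}, there is such a function $h$ with $\|Q-V-h\|_{C^k}\leq1$ on a large ball. Multiplying $Q-h$ by a cutoff gives $F$.
\end{proof}

\section{The range of the Schwartz class on a commutative space}\label{sG}

By Theorem \ref{thMar}, the map $(F_i)\mapsto\sum u_i\star\kappa_{F_i}$ is continuous with values in $\cS(M)_\tau$, and the Fourier transform of this sum is $\sum F_i\wh u_i$. In view of the open mapping theorem, we only have to show that the map is onto. After projection on the type $\tau$, this follows from the property:
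\begin{itemize}
\item[(P)] every $K$-finite $f\in\cS(M)$ is a finite sum of functions $u\star\kappa_F=F(D)u$, with $u\in\cU$ and $F\in\cS(\R^\ell)$.
\end{itemize}
This property does not depend on the generators $D_j$ (see \cite[Section 4]{ADR4}).

In the next two subsections, $G=L\ltimes N$, where $L\supset K$ is a compact Lie group, $L/K$ is connected, and $N$ is simply connected of step at most two.

\subsection{A polynomial parametrization of the spectrum}
Let $\fv$ be an $L$-invariant complement of $[\fn,\fn]$, with an invariant inner product. By \eqref{groups}, we may assume that $K\subset L\subset O(\fv)\times O(n')$ are definable. The bracket of $\fn$ need not be definable. We therefore work on the free group $N^\flat$, with Lie algebra $\fv\oplus\Lambda^2\fv$, and on $G^\flat\eqdefa L\ltimes N^\flat$. Given $f\in\cS(M)_\tau$, its tensor product with a Gaussian on the kernel of $N^\flat\to N$ is a function $f^\flat\in\cS(G^\flat/K)_\tau$ whose direct image is $f$.

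Define $\cU^\flat$ and $\DD^\flat=(\cU^\flat)^K$ as before. The algebra $\DD^\flat$ need not be commutative. Let $\Omega\geq0$ be the Casimir operator of $L$ and $\cL_\fv\geq0$ the sub-Laplacian. Choose symmetric elements $D_1=\Omega+\cL_\fv$, $D_2,\dots,D_\ell$ of $\DD^\flat$ whose symbols generate $S(\fg^\flat/\fk)^K$. Choose $u_1,\dots,u_s$ in $\cU^\flat_\tau$ whose symbols generate the module $S(\fg^\flat/\fk)_\tau$. We take them all with algebraic coefficients. By induction on the order, every $u\in\cU^\flat_\tau$ is a sum of products of the $u_i$ by ordered polynomials in the $D_j$, of degree at most $\deg u$. The images of the $D_j$ generate $\DD$.

For $2n\leq\dim\fv$ and $y=(\omega,A)\in\fv^*\times\operatorname{Hom}_\R(\fv,\C^n)$, the formula
$$\pi_y(v)\eqdefa i\omega(v)+\sum_{j=1}^n\bigl((Av)_jz_j-\overline{(Av)_j}\,\partial_{z_j}\bigr),\qquad v\in\fv,$$
defines a unitary representation of $N^\flat$ on the Fock space. Let $\Pi_y$ be the induced representation of $G^\flat$, realized on Fock-valued functions on $L$. The algebra
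$$\cR\eqdefa\C[L/K]\otimes\C[z]$$
is a dense subspace of its $K$-fixed vectors. It is a domain, because $L/K$ is connected. The stabilizer $S$ of $y$ in $L\times U(n)$ acts by left translations and linear substitutions. This action commutes with $\Pi_y$ and is by automorphisms of $\cR$. Call $S$ \emph{admissible} if $\cR$ is multiplicity free under its identity component $S^0$.

\begin{lemma}\label{admissible}
Every irreducible unitary representation of $N$ is equivalent to some $\pi_y$ with admissible stabilizer.
\end{lemma}

\begin{proof}
The representation is determined by a skew map $J$ on $\fv$ and a form $\omega$ vanishing on $(\ker J)^\perp$. The polar decomposition of $J$ identifies $(\ker J)^\perp$ with $\C^n$, and we take $A=(|J|/2)^{1/2}$. Then $S$ projects isomorphically onto the stabilizer of the class of $\pi_y$ in $L$. By Mackey's theorem, the multiplicity spaces of $S$ in $\Pi_y$ are irreducible representations of $G$. Each has at most one line of $K$-fixed vectors. So $\cR$ is multiplicity free under $S$, and its multiplicities under $S^0$ are at most $[S:S^0]$. If $h$ and $h'$ were independent highest weight vectors of the same weight, the $j+1$ products $h^ih'^{\,j-i}$ would be independent for every $j$. This is impossible.
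\end{proof}

There are finitely many conjugacy classes of stabilizers. Fix a definable representative $S$ of each admissible class, and let $Y$ be the linear space of all $y$ fixed by $S$. For $y\in Y$, each highest weight vector $h$ of $\cR$ is a joint eigenvector of $\Pi_y(\DD^\flat)$. Let $\xi\in\R^\ell$ be its eigenvalues under the $D_j$. Let $\Sigma^\flat$ be the set of all such $\xi$, and $\Sigma^\flat(T)\eqdefa\Sigma^\flat\cap\{\xi_1\leq T\}$.

\begin{lemma}\label{param}
For each $S$ there are integers $r_0\leq r$ and a definable polynomial map $\Phi:Y\times\R^r\to\R^\ell$ with the following properties.
\begin{itemize}
\item[(i)] $\Phi(Y\times\N^r)\subset\Sigma^\flat$. For $T\geq1$, each point of $\Sigma^\flat(T)$ is, for some $S$, of the form $\Phi(y,a)$ with $a\in\N^r$ and $a_j\leq CT$ for $j>r_0$.
\item[(ii)] For fixed $y$ and fixed $a_j\in\N$, $j>r_0$, the component $\Phi_1$ is an affine function of $(a_j)_{j\leq r_0}$, all of whose coefficients are nonnegative.
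\end{itemize}
\end{lemma}

\begin{proof}
Let $\cR_t$ consist of the elements of $\cR$ of degree at most $t$ in the matrix entries of $L$. The graded algebra $\bigoplus_t\cR_t$ is finitely generated. Hence so is the span of its highest weight vectors (see \cite[Theorem 9.4]{Gr}). Choose generators $h_j\in\cR_{t_j}$ that are highest weight vectors with algebraic coefficients, with $t_j=0$ exactly for $j\leq r_0$. By multiplicity one, each highest weight vector in $\cR_t$ is a multiple of some $h^a=\prod h_j^{a_j}$ with $\sum a_jt_j=t$.

Now $\Pi_y(D_i)$ is a differential operator, polynomial in $y$. By Leibniz' formula, the eigenvalue $\Phi_i(y,a)\eqdefa h^{-a}\Pi_y(D_i)h^a$ is a polynomial in $(y,a)$ with algebraic coefficients. The dominant weights of $L^0$ form a finitely generated monoid, and a weight with Casimir eigenvalue at most $T$ is a sum of $O(T)$ generators. So $\xi_1\leq T$ implies $h\in\cR_t$ with $t\leq CT$. This gives (i).

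The vectors $h^a$ are homogeneous in $z$, and are eigenvectors of both $\Omega$ and $\cL_\fv$. The part of $\Pi_y(\cL_\fv)$ that preserves the degree in $z$ is $|y|^2$ plus a nonnegative derivation. So the eigenvalue of $\cL_\fv$ is $|y|^2+\sum a_jc_j(y)$ with $c_j(y)\geq0$. That of $\Omega$ does not depend on $a_j$ for $j\leq r_0$, because then $h_j\in\C[z]$. This gives (ii).
\end{proof}

\subsection{Proof for semidirect products}
Let $h$ be a unit highest weight vector, with $\xi\in\Sigma^\flat(T)$ and $T\geq2$. Since $|y|^2\leq T$, it is an eigenvector of the full Laplacian of $N^\flat$, with eigenvalue at most $CT^2$. That Laplacian commutes with $L$, and $\|\Pi_y(Z)^ih\|\leq(\sqrt T|Z|)^i$ for $Z\in\fl$. By Lemma \ref{words}, $|\xi|\leq T^{C_0}$ for a fixed $C_0$.

Every point of $G^\flat/K$ is $\exp X\exp Z\,K$, with $X\in\fn^\flat$, $Z\in\fl$ and $|Z|\leq C$. Expand both exponentials, using \eqref{taylor} for the first. Integrate against $f^\flat$ over $|X|\leq T$, and project on the type $\tau$. We obtain a polynomial map $Q^T:\R^\ell\to\C^s$, of degree at most $T^C$, such that for every $p$
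\begin{equation}\label{jackson}
\Bigl\|\Pi_y(f^\flat)h-\sum_iQ_i^T(\xi)\Pi_y(u_i)h\Bigr\|\leq C_pT^{-p}\quad\hbox{whenever }\xi\in\Sigma^\flat(T).
\end{equation}
For $w\in\C^s$, put $|w|_\xi\eqdefa\|\sum w_i\Pi_y(u_i)h\|$. As $u_j^*\star u_i$ belongs to $\DD^\flat$, we have $|w|_\xi^2=\Gamma_\xi(w)$ on $\Sigma^\flat$, for a Hermitian form $\Gamma_\xi$ whose coefficients are definable polynomials in $\xi\in\R^\ell$.

\begin{lemma}\label{specmarkov}
For each $k$ there is $C$ as follows. Let $2\leq T\leq H$ be integers, and let $Q:\R^\ell\to\C^s$ be a polynomial map of degree at most $H$. There is a smooth map $F$, supported in $|\xi|\leq2T^{C_0}$, such that $|F(\xi)-Q(\xi)|_\xi=0$ on $\Sigma^\flat(T)$ and
$$\|F\|_{C^k}\leq H^C\sup_{\Sigma^\flat(2T)}|Q(\xi)|_\xi.$$
\end{lemma}

\begin{proof}
We may assume that the supremum is $1$. Put $P(\xi)\eqdefa\Gamma_\xi(Q(\xi))$ and $J\eqdefa C'H^2$, with $C'$ a large integer. For each $S$ and each $\alpha\in\{0,\dots,J\}^r$, call $j$ free if $j\leq r_0$ and $\alpha_j=J$. Let $X_\alpha$ be the closure of the set of points $\xi=\Phi(y,a)$ such that $\xi_1\leq T$ and $|\xi|\leq T^{C_0}$, where $y\in Y$, $a_j$ is any real number $\geq J$ if $j$ is free, and $a_j=\alpha_j$ otherwise. These compact sets cover $\Sigma^\flat(T)$, and depend definably on $(T,J,\alpha)$.

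Given such $(y,a)$, let the free coordinates range over the box $\prod[0,\lceil a_j\rceil]$. By Lemma \ref{param}, $\Phi$ maps the integer points of the box into $\Sigma^\flat(2T)$. The degree of $P\circ\Phi(y,\cdot)$ is $O(H)$, and the sides have length at least $J$. Applying \eqref{grid} in each variable, we get $|P|\leq2^r$ on $X_\alpha$.

Hence the polynomial $\eta\cdot Q(\xi)$ is bounded by $2^{r/2}$ on the compact sets
$$\bigl\{(\xi,\eta)\in X_\alpha\times\C^s:\ |\eta\cdot w|^2\leq\Gamma_\xi(w)\hbox{ for all }w\in\C^s\bigr\}.$$
Theorem \ref{thE} extends it from their union to a smooth $\wt F$ with $\|\wt F\|_{C^{k+1}}\leq H^C$. Let $F(\xi)$ be the complex gradient $\partial_\eta\wt F(\xi,0)$. For $\xi\in\Sigma^\flat(T)$, the set of allowed $\eta$ is balanced. Differentiating $\wt F(\xi,\zeta\eta)=\zeta\,\eta\cdot Q(\xi)$ at $\zeta=0$ gives $\eta\cdot(F-Q)(\xi)=0$ for all of them, that is, $|F-Q|_\xi=0$. A cutoff completes the proof.
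\end{proof}

Let $\mathcal E$ be the Fr\'echet quotient of $\cS(\R^\ell)^s$ by the maps $F$ with $|F(\xi)|_\xi=0$ on $\Sigma^\flat$. Put $\chi_i(\xi)\eqdefa\chi(2^{-i}\xi_1)$ and $Q^{(i)}\eqdefa Q^{2^{i+1}}$. Since $\Sigma^\flat(2^i)$ is bounded, $\chi_iQ^{(i)}$ defines an element of $\mathcal E$. For any $p$,
$$\chi_{i+1}Q^{(i+1)}-\chi_iQ^{(i)}=\chi_i\,\bigl(Q^{(i+1)}-Q^{(i)}\bigr)+\frac{\chi_{i+1}-\chi_i}{\xi_1^p}\;\xi_1^pQ^{(i+1)}.$$
By \eqref{jackson}, $|Q^{(i+1)}-Q^{(i)}|_\xi\leq C_p2^{-ip}$ on $\Sigma^\flat(2^{i+1})$. Since $\xi_1^p\|\Pi_y(f^\flat)h\|\leq\|D_1^pf^\flat\|_{L^1}$, we also have $|\xi_1^pQ^{(i+1)}|_\xi\leq C_p$ on $\Sigma^\flat(2^{i+2})$. Apply Lemma \ref{specmarkov} to these two polynomial maps, whose degrees are at most $2^{Ci}+p$. Each seminorm of the difference in $\mathcal E$ is then at most $C_p2^{(C-p)i}$, with $C$ independent of $p$.

So the sequence converges in $\mathcal E$. By \eqref{jackson}, a representative $F$ of the limit satisfies $\Pi_y(f^\flat)h=\sum F_i(\xi)\Pi_y(u_i)h$ for all $y$ and $h$.

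Now return to $G$, and put $g\eqdefa f-\sum u_i\star\kappa_{F_i}$. For $y$ as in Lemma \ref{admissible}, conjugated so that its stabilizer is one of our representatives, $\Pi_y(g)$ annihilates all highest weight vectors. It commutes with $S$, so it annihilates $\cR$ and is zero. The regular representation of $G$ is a direct integral of such $\Pi_y$. Therefore $g=0$, which proves (P).

\subsection{The general case}
First let $G$ and $K$ be connected. We may assume that $G$ acts effectively. By Vinberg's structure theorem (\cite{Vi}, see \cite[Theorem 13.3.20]{Wo}), $\fg=\fl\ltimes\fn$, where $\fl$ is reductive and contains $\fk$, and $\fn$ is nilpotent of step at most two. Polynomial growth forces $[\fl,\fl]$ to be compact. So the analytic subgroup $L'$ with Lie algebra $\fk+[\fl,\fl]$ is compact. Let $\fa$ be a central complement of that algebra in $\fl$, and let $N$ be the simply connected group of $\fn$. Then $G_1\eqdefa(L'\times\fa)\ltimes N$ is a covering group of $G$, and $M_1\eqdefa G_1/K$ has the same algebra $\DD$.

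The elements of $\fa$ commute with $K$, so they define vector fields belonging to $\DD$. Their flows are right translations, and commute with $\DD$ since $\DD$ is commutative. Letting $\fa$ act in this way, we get a transitive action of $G_2\eqdefa L'\ltimes(N\times\fa)$ on $M_1$, with stabilizer $K$, that commutes with $\DD$. Invariant operators correspond bijectively to $K$-invariant distributions at the base point, so $\DD$ is exactly the algebra of $(G_2,K)$. In particular, $G_2$ preserves any $G_1$-invariant metric, whose Laplacian lies in $\DD$. The two groups thus define the same Schwartz class and the same operators $F(D)$. As (P) holds for $(G_2,K)$, it holds for $(G_1,K)$.

Summation over the fibres maps $\cS(M_1)$ onto $\cS(M)$. Indeed, one may cut $f$ by a uniform partition of unity and lift each piece to a sheet nearest to the base point. This map commutes with $K$ and sends $u\star\kappa_F$ to the corresponding function on $M$. So (P) holds for $(G,K)$.

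Finally, let $G$ and $K$ be arbitrary. Then $M^0\eqdefa G^0/K^0$ is a finite covering of $M$, and $\DD$ is the algebra of invariants of the finite group $\Gamma\eqdefa K/K^0$ in the algebra $\DD^0$ of $M^0$. The latter is commutative. Otherwise the leading term of the commutator would be a nonzero biderivation of the domain $\operatorname{gr}\DD^0$. It would vanish on $\operatorname{gr}\DD$, over which $\operatorname{gr}\DD^0$ is algebraic, and this is absurd. So (P) holds on $M^0$.

Take as generators $D^0$ of $\DD^0$ a basis of a $\Gamma$-stable real space of symmetric operators, of dimension $\ell_0$. Let $\rho$ be a system of real generators of the $\Gamma$-invariant polynomials on $\R^{\ell_0}$. Then $\rho(D^0)$ generates $\DD$. Property (P) for $(\Gamma\ltimes\R^{\ell_0},\Gamma)$, proved above, says that every Schwartz function on $\R^{\ell_0}$ is a finite sum of products $P\cdot(F\circ\rho)$, with $P$ a polynomial and $F$ Schwartz. So the lift of $f$ to $M^0$ is a finite sum of functions $F(\rho(D^0))u$. Summing over the fibres gives (P) on $M$. Theorem \ref{thG} is proved.\qed

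\appendix
\section{Useful tools}

We use Tarski's theorem, definable choice, cell decomposition in families and the frontier inequality $\dim(\overline A\setminus A)<\dim A$; see \cite{BCR,vdD}. The other facts quoted above are the following.

\begin{enumerate}
\renewcommand{\theenumi}{A\arabic{enumi}}
\item\label{puiseux} \emph{Puiseux's theorem with parameters} (see \cite{Pa}). Let $g$ be a bounded semialgebraic function on $U\times(0,1)$, with $U\subset\R^d$. There are an integer $q$ and a semialgebraic subset of $U$ of dimension less than $d$, outside which $g(u,s^q)$ extends analytically near $(u,0)$. If $g$ satisfies a nontrivial polynomial equation of degree at most $D$, one may take $q=D!$. So $q$ is uniform in a definable family.

\item\label{nested} \emph{Linear nested approximation} (a case of Popescu's theorem, see \cite[Theorem 2.1]{CPR}). Over any field, consider a linear system whose coefficients are algebraic power series in $(x,x')$. Suppose that it has a formal solution in which certain unknowns depend only on $x$. Then it has an algebraic solution with the same property, that agrees with the formal one to any prescribed order.

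\item\label{whitney} \emph{Whitney's spectral theorem} (see \cite[Chapter II]{Mal}). A function belongs to the closure of an ideal of $C^k(\R^\ell)$ if its $k$-jet at each point is the $k$-jet of an element of the ideal. We apply it to the ideal generated by the smooth functions vanishing on $X$. These functions are dense in that ideal.

\item\label{groups} \emph{Compact groups.} A finite-dimensional representation of a compact Lie group has finitely many orbit types. If the group and the representation are definable, each orbit type contains an algebraic point, by Tarski's theorem, and the stabilizer of that point is definable. Every closed subgroup of a compact linear group is the stabilizer of a vector in a sum of tensor powers. So a closed subgroup of a definable compact linear group is conjugate to a definable one.

\item\label{grid} \emph{The inequality of Ehlich and Zeller.} If $P$ is a real polynomial of degree at most $n$ and $J\geq2n^2$ is an integer, then $\max_{[0,J]}|P|\leq2\max_{\{0,\dots,J\}}|P|$. Indeed, Markov's inequality gives $|P'|\leq\max_{[0,J]}|P|$ on $[0,J]$, and each point is within $1/2$ of an integer.
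\end{enumerate}

\end{document}
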